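\documentclass[11pt,a4paper]{amsart}
\usepackage{latexsym,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{ques}{Question}[section]
\newtheorem{coro}{Corollary}[section]
\newcommand{\dg}[1]{\boldsymbol{#1}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\head}[1]{\vspace{4pt}\noindent\textbf{#1}}

\begin{document}
\title[The join property and the definability of $0'$]{The join property, minimal complements and the definability of $\dg{0}'$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It has been asked whether $\dg{0}'$ is the least Turing degree such that all degrees above it satisfy the join property. We show that it is not: there is an incomplete c.e.\ degree of this kind. The corresponding definition using complementation fails as well. A variant using minimal complements, on the other hand, does define $\dg{0}'$.
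\end{abstract}

\maketitle

\section{Introduction}

The Turing degrees classify sets of natural numbers according to how hard they are to compute, one degree lying below another when the sets in the second can be used to compute those in the first. After the least degree $\dg{0}$, the most familiar is $\dg{0}'$, the degree of the halting problem $K$. Shore and Slaman \cite{SS} proved that $\dg{0}'$ can be defined from the ordering alone, and Shore \cite{Sh} later found a second definition. Both depend on coding machinery, and there has been a sustained effort, surveyed in \cite{LP}, to find a simple order theoretic property which does the same job. One candidate arises as follows.

\begin{defin}
A degree $\dg{b}$ satisfies the \textbf{join property} if, whenever $\dg{0}<\dg{c}<\dg{b}$, there is $\dg{g}<\dg{b}$ with $\dg{c}\vee\dg{g}=\dg{b}$. It satisfies the \textbf{complementation property} if $\dg{g}$ can always be chosen with $\dg{c}\wedge\dg{g}=\dg{0}$. We call $\dg{a}$ a \textbf{base} for a property if every $\dg{b}\geq\dg{a}$ satisfies it.
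\end{defin}

Posner and Robinson \cite{PR} showed that $\dg{0}'$ is a base for the join property.

\begin{ques}[see Barmpalias, Day and Lewis-Pye {\cite[Section 9]{BDL}}]\label{q}
Is $\dg{0}'$ the least base for the join property?
\end{ques}

The strongest positive results concern the generalized jump classes. Downey, Greenberg, Lewis and Montalb\'an \cite{DGLM} proved that all non-GL$_2$ degrees satisfy join. Every GH$_1$ degree satisfies complementation, by Greenberg, Montalb\'an and Shore \cite{GMS}, and is the join of two minimal degrees, by Ellison and Lewis \cite{EL}. None of this gives a new base, since by the relativized Posner--Robinson theorem every $\dg{a}\not\geq\dg{0}'$ lies below a GL$_1$ degree. In the other direction, Lewis \cite{L12} showed that no low degree is a base for join, and Cai went further.

\begin{theo}[Cai \cite{Cai}]
No array recursive degree, and no low$_2$ computably enumerable (c.e.) degree, is a base for the join property.
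\end{theo}

We answer question \ref{q} in the negative. In fact $\dg{0}'$ is not even a minimal base.

\begin{theo}\label{join}
There is a c.e.\ degree $\dg{a}<\dg{0}'$ such that every degree above $\dg{a}$ satisfies the join property.
\end{theo}

One might hope to repair the definition by asking for complements. The next theorem rules this out, because its hypothesis is closed upwards.

\begin{theo}\label{comp}
Suppose that $\dg{h}\leq\dg{b}$, that $\dg{h}'\geq\dg{0}''$, and that $\dg{b}$ computes a function which is not dominated by any function computable in $\dg{h}'$. Then $\dg{b}$ satisfies the complementation property and is the join of two minimal degrees.
\end{theo}

\begin{coro}\label{noleast}
For every $\dg{x}$ there is a base $\dg{a}$ for the complementation property with $\dg{a}\wedge\dg{x}=\dg{0}$. Neither join nor complementation has a least base.
\end{coro}

The picture changes when the complements are required to be minimal. Here the starting point is:

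\begin{theo}[Lewis \cite{L05}]\label{mcp}
If $\dg{b}\geq\dg{0}'$ and $\dg{0}<\dg{c}<\dg{b}$, then there is a minimal degree $\dg{m}$ with $\dg{c}\vee\dg{m}=\dg{b}$.
\end{theo}

\begin{defin}
We say that $\dg{a}$ \textbf{secures} $\dg{c}$ if $\dg{a}\geq\dg{c}$ and every $\dg{b}\geq\dg{a}$ other than $\dg{c}$ is the join of $\dg{c}$ with a minimal degree.
\end{defin}

\begin{theo}\label{secure}
\begin{enumerate}
\item If $\dg{c}>\dg{0}$ is c.e., then $\dg{a}$ secures $\dg{c}$ iff $\dg{a}\geq\dg{0}'$.
\item If $\dg{c}\not\leq\dg{0}'$ and $\dg{y}\not\leq\dg{c}$, then some $\dg{a}\not\geq\dg{y}$ secures $\dg{c}$.
\end{enumerate}
\end{theo}

\begin{coro}\label{def}
$\dg{0}'$ is the greatest degree $\dg{y}$ with the following property: for some non-zero $\dg{c}\not\geq\dg{y}$, every degree which secures $\dg{c}$ lies above $\dg{y}$.
\end{coro}

\begin{proof}
By (1), any incomplete non-zero c.e.\ degree witnesses the property for $\dg{0}'$. If $\dg{c}$ witnesses it for $\dg{y}$, then $\dg{c}\leq\dg{0}'$ by (2). So $\dg{0}'$ secures $\dg{c}$ by theorem \ref{mcp}, and $\dg{y}\leq\dg{0}'$.
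\end{proof}

We leave open whether $\dg{0}'$ is the least base for the property in theorem \ref{mcp}, and whether complementation has a base strictly below $\dg{0}'$.

\vspace{4pt}
We write $\varphi_j$ for the $j$th partial computable function, $\Phi_e$ for the $e$th Turing functional and $\lambda$ for the empty string. For a finite oracle $\tau$, $\Phi(\tau)$ is a finite string, computable from $\tau$ and monotone in $\tau$. Outputs are binary unless the context requires otherwise. Two strings are a $\Phi$-\textbf{splitting} if their images are incompatible. A \textbf{real} is an element of $2^{\omega}$. Familiarity with Spector's construction of a minimal degree is assumed.

\section{The join property}

In the Posner--Robinson argument, a requirement is met by finding a place at which the given set $C$ departs from a certain partial computable function. We begin by measuring how long that takes.

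\begin{defin}
Let $C$ be incomputable. We let $k_C(j)$ be the least $k$ such that $\varphi_j(k)$ does not converge to $C(k)$. We let $r_C(n)$ be the least $r\geq n$ such that, for all $j\leq n$, we have $k_C(j)\leq r$ and each convergent computation $\varphi_j(k)$ with $k\leq k_C(j)$ takes at most $r$ steps. If $\Phi_i(C)$ is total, $u_i(n)$ is the maximum of $n$ and the running times of $\Phi_i(C;x)$ for $x\leq n$.
\end{defin}

The next lemma combines the coding of \cite{PR}, run against a time bound as in \cite{DGLM}, with the use of splittings to obtain a minimal pair, as in Slaman and Steel \cite{SlSt}.

\begin{lem}\label{code}
Let $C\leq_T B$ be incomputable and let $f\leq_T B$. There is $G$ with $C\oplus G\equiv_T B$ such that $\Phi_i(C)\not\leq_T G$ whenever $\Phi_i(C)$ is total and incomputable and $f$ is not dominated by $u_i\circ r_C$.
\end{lem}

\begin{proof}
Requirement $q=\langle e,i\rangle$ asks that if $\Phi_e(G)=\Phi_i(C)$ is total then it is computable. For $a<2$ put $\sigma[q,k,a]=\sigma0^q10^k1a$. Let $j(\sigma,q)$ be an index for the following machine. On input $k$ it searches for $a<2$, two extensions $\tau_0,\tau_1$ of $\sigma[q,k,a]$, and $x$ with $\Phi_e(\tau_0;x)\!\downarrow\neq\Phi_e(\tau_1;x)\!\downarrow$. For the first such tuple found it outputs $1-a$, taking at least $x$ steps to do so.

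Let $h$ be computable and strictly increasing, with $j(\sigma,q)\leq h(t)$ whenever $q\leq|\sigma|\leq t$. We may assume $f$ is non-decreasing. Put $N_t=f(h(t+1))$. If $f(m)>u_i(r_C(m))$ and $h(t)\leq m<h(t+1)$, then
\begin{equation}\label{good}
N_t\geq u_i(r_C(h(t))).
\end{equation}
So if $f$ is not dominated by $u_i\circ r_C$, then (\ref{good}) holds for infinitely many $t$.

\head{Stage 0.} The current string is $\lambda$.

\head{Stage $t>0$.} Let $\sigma$ be the current string. Requirements act either by a \emph{splitting} or by an \emph{exit}, and an exit comes with a \emph{pending} computation. A requirement is \emph{dormant} if it has previously acted by a splitting, or by an exit whose pending computation does not converge in $N_t$ steps. For each $q=\langle e,i\rangle\leq|\sigma|$ which is not dormant, find the least $k$ such that $\varphi_{j(\sigma,q)}(k)$ does not converge to $C(k)$ in $N_t$ steps.
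\begin{itemize}
\item If this computation does not converge in $N_t$ steps, then $q$ offers the exit $\sigma[q,k,1-C(k)]$, with this computation pending.
\item Otherwise it has found $x$ and $\tau_0,\tau_1\supseteq\sigma[q,k,C(k)]$. If $\Phi_i(C;x)$ converges in $N_t$ steps, then $q$ offers the first side $\tau_\varepsilon$ of this splitting with $\Phi_e(\tau_\varepsilon;x)\neq\Phi_i(C;x)$. If not, $q$ makes no offer.
\end{itemize}
Let $\tau$ be the offer of the least $q$ which makes one, or $\sigma[0,0,1-C(0)]$ if there is none. If $|\tau|\geq t$, do nothing. Otherwise this $q$, if it exists, \emph{acts}, and we replace $\sigma$ by $\tau B(n)$, where $n$ is the number of earlier replacements.

\head{The verification.} At stage $t$ the current string has length at most $t$. For a given $\sigma$ there are only finitely many possible $\tau$, since $k\leq k_C(j(\sigma,q))$. So every current string is eventually replaced, and the union $G$ of these strings is computable in $B$.

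Given $\sigma$, an oracle for $C\oplus G$ finds the next string as follows. Read off $q,k,a$ with $\sigma[q,k,a]\subset G$. If $a\neq C(k)$, this string is $\tau$. If $a=C(k)$, then $\varphi_{j(\sigma,q)}(k)$ converges, and $\tau$ is whichever of $\tau_0,\tau_1$ is an initial segment of $G$. The following bit of $G$ is the next bit of $B$. Thus $C\oplus G\equiv_T B$.

Call a requirement \emph{finished} once it has acted by a splitting, or by an exit whose pending computation diverges. In the second case there is no $\Phi_e$-splitting above the exit. So a finished requirement is satisfied, and it is dormant ever after.

Suppose that (\ref{good}) holds infinitely often for $i$, but that $q=\langle e,i\rangle$ is never finished. Take $t$ satisfying (\ref{good}) and so large that the current string $\sigma$ has length at least $q$, and every $q'<q$ which is ever finished is already finished. Let $\sigma$ be replaced at stage $t'\geq t$. Since $|\sigma|\leq t$, the bound $N_{t'}$ suffices for every convergent computation $\varphi_{j(\sigma',q')}(k)$ consulted at stage $t'$, including the pending ones. It also suffices for $\Phi_i(C;x)$, because $x\leq r_C(h(t))$. So $q$ is not dormant and makes an offer. Some $q'\leq q$ therefore acts at stage $t'$. It was not finished before and is finished afterwards, a contradiction.
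\end{proof}

To prove theorem \ref{join} we need one incomplete set which lets us escape $r_C$ for every $C$. If $\varphi_j$ is total we can simply wait for it to disagree with $C$. If it is not, the time required has a bound which does not depend on $C$. It is enough to distinguish these cases correctly infinitely often, provided we never wait for ever.

\begin{lem}\label{low}
Uniformly in $X$ we can enumerate a set $W\not\leq_T X$ such that, for infinitely many $n$, no convergent computation $\Phi_x(X\oplus W_s;x)[s]$ with $x\leq n\leq s$ is ever destroyed by a later enumeration.
\end{lem}

\begin{proof}
Let $W^X_i$ be the $i$th set c.e.\ in $X$. Let $b(i,s)$ be the last stage $\leq s$ at which a number less than $i$ acted, or $0$ if there is none. At stage $s+1$, look for the least $i\leq s$ which has not acted and for which some $z\in W^X_{i,s}$ exceeds $2i$ and the uses of all convergent computations $\Phi_x(X\oplus W_s;x)[s]$ with $x\leq b(i,s)$. This $i$, if there is one, acts by enumerating the least such $z$ into $W$.

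Let $n_i=\lim_s b(i,s)$. A number $i'$ acting at a stage $s+1>n_i$ has $i'\geq i$, and so $b(i',s)\geq n_i$. Hence $n_i$ has the stated property. It follows that the uses which $i$ must respect are bounded, so $i$ acts if $W^X_i$ is infinite. Thus $W$ is simple relative to $X$, and the $n_i$ are unbounded.
\end{proof}

\begin{proof}[Proof of theorem \ref{join}]
The pseudojump inversion theorem of Jockusch and Shore \cite{JSh} says that for each $e$ there is a c.e.\ set $A$ with $A\oplus W_e^A\equiv_T K$. Applying it to the enumeration in lemma \ref{low}, we get a c.e.\ set $A<_T A\oplus W\equiv_T K$.

If $\varphi_j$ is not total, let $\theta(j)$ be the greatest running time of $\varphi_j$ on the arguments before its first divergence ($0$ if there are none). If $\varphi_j$ is total, leave $\theta(j)$ undefined. Then $\theta$ is partial computable in $K$, so there is a strictly increasing computable $x(j)$ with $\theta(j)\simeq\Phi_{x(j)}(A\oplus W;x(j))$. Let $\psi(m,j)$ be the value of $\Phi_{x(j)}(A\oplus W_s;x(j))[s]$ for the least $s\geq x(m+1)$ at which this converges. Then $\psi$ is partial computable in $A$, and $\psi(m,j)$ converges whenever $\theta(j)$ does. If $n$ is as in lemma \ref{low} and $x(m)\leq n<x(m+1)$, then
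\begin{equation}\label{exact}
\psi(m,j)\simeq\theta(j)\quad\mbox{for all }j\leq m.
\end{equation}
So (\ref{exact}) holds for infinitely many $m$.

Now let $B\geq_T A$ and let $C<_T B$ be incomputable. For $j\leq m$ run two searches in parallel. The first computes $\varphi_j(0),\varphi_j(1),\dots$ in turn, until a value differing from $C$ appears. The second computes $\psi(m,j)$. The first halts if $\varphi_j$ is total, and the second halts if it is not. If the first halts sooner, let $f(m,j)$ be the maximum of $k_C(j)$ and the running times observed. Otherwise let $f(m,j)$ be the maximum of $v=\psi(m,j)$ and the least $k$ such that $\varphi_j(k)$ does not converge to $C(k)$ in $v$ steps. Put $f(m)=m+1+\max_{j\leq m}f(m,j)$. Then $f\leq_T B$, and $f(m)>r_C(m)$ whenever (\ref{exact}) holds.

Let $\Phi_i$ be the identity functional, and let $u\geq u_i$ be computable and strictly increasing. Lemma \ref{code}, applied to $u\circ f$, gives $G$ with $C\oplus G\equiv_T B$ and $C\not\leq_T G$. In particular $G<_T B$.
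\end{proof}

\section{The complementation property}

Fix $H\leq_T B$ and $f\leq_T B$ as in the hypothesis of theorem \ref{comp}. If the functions $u_i\circ r_C$ grow slowly enough, lemma \ref{code} provides a complement for $C$. If they do not, then $C$ can name very large numbers. We shall use these to tell a decoder how much of $G$ to skip, which leaves us free to carry out Spector's construction in the gaps.

\begin{defin}
A partial function is \textbf{small} if it is bounded on its domain by a total function computable in $H'$. A set $C\leq_T B$ is \textbf{wild} if there are a partial $C$-computable function $p$ and a $B$-computable set $E\subseteq\mathrm{dom}(p)$ such that $p\upharpoonright E$ is not small. Otherwise $C$ is \textbf{tame}.
\end{defin}

Bounds may be taken non-decreasing, so the small total functions are closed under composition. Since $f$ is not small, $B$ is wild.

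\begin{lem}\label{tame}
If $C$ is incomputable and tame, then $k_C$, $r_C$ and all total functions computable in $C$ are small.
\end{lem}

\begin{proof}
For the last assertion take $E=\omega$. By Martin \cite{Ma}, $H'\geq_T\emptyset''$ holds iff $H$ computes a function dominating all computable functions. Let $d\leq_T H$ be such a function. Put $p(\langle j,c\rangle)=k_C(j)$ if $\varphi_j(k_C(j))$ converges, leaving it undefined otherwise. Let $E$ be the set of $\langle j,c\rangle$ such that $\varphi_j(k)$ converges in $d(k)+c$ steps for all $k\leq k_C(j)$. Then $p$ is partial computable in $C$ and $E\subseteq\mathrm{dom}(p)$. Also $E\leq_T B$, since we can try $k=0,1,\dots$ until we run out of time or see a disagreement with $C$. So $p\upharpoonright E$ has a bound $M\leq_T H'$.

Now $H'$ can decide whether $\varphi_j$ is total. If it is not, $H'$ finds its first divergence, which bounds $k_C(j)$. If it is, $H'$ finds $c$ such that $\varphi_j(k)$ converges in $d(k)+c$ steps for every $k$, and then $k_C(j)\leq M(\langle j,c\rangle)$. So $k_C$ is small. Since $K$ can bound running times, $r_C$ is small too.
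\end{proof}

\begin{lem}\label{wild}
If $C$ is wild, there is a wild set $G$ of minimal degree with $C\oplus G\equiv_T B$.
\end{lem}

\begin{proof}
Let $p$ and $E$ witness that $C$ is wild. We may assume $0\in E$. The function $P(n)=\max\{p(m):m\in E,\ m\leq n\}$ is non-decreasing, computable in $B$ and not small.

\head{Trees.} Let $T_j=\{\sigma\in2^{<\omega}:\varphi_j(\sigma)=1\}$. Call $j$ \emph{perfect} if $\varphi_j$ is total and $T_j$ is a non-empty downward closed set in which every string has incompatible extensions.

For $\mu\in 2^{<\omega}$ we define $T_j(\sigma;\mu)$ by walking up from $\sigma$. At a string $\xi$, compute $\varphi_j(\xi0)$ and $\varphi_j(\xi1)$. If exactly one value is $1$, go to that successor. If both are, use the next bit of $\mu$ to choose. If neither is, diverge. Stop when $\mu$ is used up. This is partial computable, and incompatible $\mu$ give incompatible results.

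Spector's construction gives a computable function $j'=\mathrm{sub}(j,\sigma,e,a)$ such that, when $j$ is perfect and $\sigma\in T_j$:
\begin{itemize}
\item if $a=0$, then $j'$ is perfect and $T_{j'}$ consists of the strings in $T_j$ compatible with $\sigma$;
\item if $a=1$ and $T_j$ has $\Phi_e$-splittings above each of its strings extending $\sigma$, then $j'$ is perfect, and each path $X$ through $T_{j'}$ extends $\sigma$ and is computable in $\Phi_e(X)$.
\end{itemize}
We arrange that $T_{j'}\subseteq T_j$ in all cases, by checking membership of $T_j$ before answering $1$.

There is a total function $Q\leq_T\emptyset''$ with the following property. If $j$ is perfect and $\rho\in T_j$, then $Q(j,\rho,e)=(\zeta,a)$, where $\rho\subseteq\zeta\in T_j$ and $\zeta$ is not an initial segment of $\varphi_e$. Moreover either $a=0$ and $T_j$ has no $\Phi_e$-splitting above $\zeta$, or $a=1$ and $T_j$ has $\Phi_e$-splittings above each of its strings extending $\zeta$. By the limit lemma, $Q=\lim_tQ_t$ for an approximation computable in $H$.

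\head{States and moves.} A \emph{state} of \emph{size} $n$ is a string $\sigma$ of length $n$ with a list of \emph{entries} $(\rho_e,\sigma_e,a_e)$, $e<l$, where $l\leq n$, $\rho_e\subseteq\sigma_e\subseteq\sigma$ and $a_e<2$. There are finitely many states of each size. A state determines indices $j_0,\dots,j_l$, where $j_0$ is a fixed index for $2^{<\omega}$ and $j_{e+1}=\mathrm{sub}(j_e,\sigma_e,e,a_e)$. Its \emph{addresses} are the pairwise incompatible strings
\[ \rho(i,m,b)=T_{j_l}(\sigma;0^{\langle i,m,b\rangle}1)\qquad(i\leq l,\ m\leq n,\ b<2), \]
and it is \emph{ready} if these are all defined.

A \emph{move} with \emph{gap} $y$ from a ready state consists of an address $\rho=\rho(i,m,b)$, a string $\tau\supseteq\rho$ of length $|\rho|+y$, and $a<2$. It produces the state whose string is $\sigma'=T_{j_i}(\tau;a)$, and whose list consists of the first $i$ old entries followed by $(\rho,\sigma',a)$. The move is \emph{legal} if $\sigma'$ is defined and the new state is ready. Readiness and legality are c.e.\ conditions.

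Entry $e$ is \emph{correct} if $Q(j_e,\rho_e,e)=(\zeta,a_e)$ for some $\zeta\subseteq\sigma_e$, and \emph{$t$-correct} if this holds with $Q_t$ in place of $Q$. In states produced by legal moves we have $\rho_e,\sigma_e\in T_{j_e}$. So if the first $i$ entries are correct, then by induction $j_0,\dots,j_i$ are perfect. Moreover, for $e<i$, each path $X$ through $T_{j_{e+1}}$ satisfies
\[ \mathcal{M}_e:\quad X\neq\varphi_e,\mbox{ and }\Phi_e(X)\mbox{ is partial, is computable, or computes }X. \]

\head{The construction.} Begin with the string $\lambda$ and the empty list. At stage $s$ we have a ready state of size $n_s$. Let $y=P(n_s)$, let $m\leq n_s$ be the least member of $E$ with $p(m)=y$, and let $b=B(s)$.

For each $t\geq y$ we try to compute a candidate move. Let $i$ be the least $e<l$ such that entry $e$ is not $t$-correct, or $l$ if there is none. Put $\rho=\rho(i,m,b)$ and $(\zeta,a)=Q_t(j_i,\rho,i)$. If $|\zeta|>|\rho|+y$, replace $(\zeta,a)$ by $(\rho,0)$. Evaluate $\varphi_{j_i}$ on all strings of length $|\rho|+y$, and let $\tau$ be the leftmost of these which is in $T_{j_i}$ and extends $\zeta$. The candidate is $(\rho,\tau,a)$.

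Dovetailing over $t\geq y$, we carry out the first candidate which is seen to be a legal move. There is one. For large $t$ the relevant values of $Q_t$ are those of $Q$, so $j_i$ is perfect. The new index $j_{i+1}$ is then perfect as well, and its tree contains $\sigma'$, so the new state is ready.

\head{The verification.} The union $G$ of the strings of the states is computable in $B$. Given the state at stage $s$, an oracle for $C\oplus G$ finds the address which $G$ extends, and hence $i$, $m$ and $B(s)$. It computes $y=p(m)$ from $C$ and reads $\tau$ from $G$. It then follows $T_{j_i}$ from $\tau$ to the next branching and reads $a$. This gives the next state, so $C\oplus G\equiv_T B$.

We claim that
\begin{equation}\label{often}
\mbox{for every total $F\leq_T H'$ there are infinitely many $s$ with }P(n_s)\geq F(n_s).
\end{equation}
There is a function $N(n,y)\leq_T K$, non-decreasing in both arguments, which bounds the size of any state obtained from one of size $\leq n$ by a legal move with gap $\leq y$. Suppose (\ref{often}) fails for $F$, which we may take to be non-decreasing. For large $s$ and $n_s\leq n<n_{s+1}$ we then have
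\[ P(n)\leq P(n_{s+1})<F(n_{s+1})\leq F(N(n,F(n))). \]
This makes $P$ small, a contradiction.

For the ready states of size $\leq n$, consider the finitely many triples $(j_e,\rho_e,e)$ and $(j_i,\rho(i,m,b),i)$. Using $H'$ we can find a number $M(n)$ which bounds the settling times of $Q_t$ on these triples and the lengths of the resulting strings $\zeta$. Call $s$ \emph{good} if $P(n_s)\geq M(n_s)$. By (\ref{often}) there are infinitely many good stages.

At a good stage we keep precisely the longest initial list of correct entries, and we add one more correct entry. All of these are $t$-correct for every $t\geq P(n_s)$, so no later stage removes them. Hence each entry is eventually permanent and correct. Once entry $e$ is permanent, all later addresses lie in $T_{j_{e+1}}$. So $G$ satisfies every $\mathcal{M}_e$ and has minimal degree.

Finally, at a good stage $\tau$ is an initial segment of the leftmost path through $T_{j_i}$ extending $\zeta$. This path is computable, with an index $j\leq L(n_s)$ for a fixed $L\leq_T\emptyset''$, and $k_G(j)\geq|\tau|\geq P(n_s)$. If $k_G$ had a non-decreasing bound $F\leq_T H'$, then (\ref{often}) would fail for $\max(M,F\circ L+1)$. So $k_G$ is not small, and $G$ is wild by lemma \ref{tame}.
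\end{proof}

\begin{proof}[Proof of theorem \ref{comp}]
Let $\emptyset<_T C<_T B$. If $C$ is tame, then $u_i\circ r_C$ is small whenever $\Phi_i(C)$ is total, and so does not dominate $f$. Lemma \ref{code} then gives a complement for $C$. If $C$ is wild, take $G$ from lemma \ref{wild}. It is not computable in $C$, since $B$ is not, and being of minimal degree it is a complement for $C$.

For the second assertion, apply lemma \ref{wild} with $C=B$ to get a wild $G_0$ of minimal degree, and then apply it again with $C=G_0$.
\end{proof}

\begin{proof}[Proof of corollary \ref{noleast}]
Build $d\in\omega^\omega$ using conditions $(\sigma,g)$, with $g$ computable, which demand that $d$ extends $\sigma$ and majorizes $g$ from $|\sigma|$ on. By increasing $g$ we make $d$ dominate all computable functions. Given $e$ and an incomputable $X$ of degree $\leq\dg{x}$, ask whether two finite strings obeying the current condition form a $\Phi_e$-splitting. If so, take one whose image disagrees with $X$. If not, $\Phi_e(d)$ is partial or computable. Thus $d'\geq_T\emptyset''$ and $d$ computes no such $X$.

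By the same splitting argument, for each such $X$ the set of $f\in\omega^\omega$ with $X\leq_T d\oplus f$ is meager. So is the set of $f$ dominated by any one function. Hence there is $f$, not dominated by any function computable in $d'$, such that $d\oplus f$ computes no such $X$. By theorem \ref{comp} the degree of $d\oplus f$ is the required base. A least base for either property would therefore be $\dg{0}$, but not every degree satisfies join \cite{L12}.
\end{proof}

\section{Cupping partners of c.e.\ degrees}

Let $m_K(n)$ be the least $s$ with $K_s\upharpoonright n=K\upharpoonright n$. Downey, Jockusch and Stob \cite{DJS} showed that a degree is array nonrecursive iff it computes a function $g$ with $g(n)\geq m_K(n)$ for infinitely many $n$, and that no such degree is minimal. Part (1) of theorem \ref{secure} is therefore a consequence of theorem \ref{mcp} and the following result. (Taking $G=\emptyset$ in it shows that $Z\not\leq_T C$.)

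\begin{theo}\label{anr}
Let $C$ be c.e., $C\leq_T A$ and $K\not\leq_T A$. There is $Z$ such that every $G$ with $C\oplus G\equiv_T A\oplus Z$ is of array nonrecursive degree.
\end{theo}

The idea is that $G$ can approximate $Z$, and that $Z$ tells it to wait for certain numbers to enter $K$. A first instruction holds $G$ still for longer than $A$ can foresee. During that time a second instruction, naming the last number below $n$ to enter $K$, is delivered.

\begin{proof}
$Z$ will be an infinite sequence of pairs of numbers. For finite such sequences write $\tau\supseteq_p\sigma$ if $\tau$ extends $\sigma$ and every added pair $(\pi,k)$ with $\pi<p$ has $k\in K$. This relation is c.e. A condition is a pair $(\sigma,p)$, and $(\tau,q)$ extends it if $q\geq p$ and $\tau\supseteq_p\sigma$. Let $Z$ be given by a filter which is generic for the countably many sets of conditions arising below. In particular $|\sigma|$ and $p$ are unbounded on the filter.

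Suppose that $G=\Phi(A\oplus Z)$ and $\Psi(C\oplus G)=Z$. Let $Z_t$ be the finite sequence which $\Psi(C_t\oplus G)$ outputs in $t$ steps. Say that $(\tau,s)$ \emph{confirms} $\sigma$ if $\Psi(C\oplus\Phi(A\oplus\tau))$ outputs $\sigma$ within $s$ steps, and $C_s$ agrees with $C$ on the use of this computation. This relation is computable in $A$. If it holds and $\tau\subset Z$, then $Z_t\supseteq\sigma$ for all $t\geq s$.

Let $D$ be the set of conditions $(\sigma,q)$ for which no $(\tau,s)$ with $\tau\supseteq_q\sigma$ confirms $\sigma$. The filter does not meet $D$, because $\Psi(C\oplus G)=Z$. So it contains some $(\sigma_0,p)$ with no extension in $D$. It also contains an extension $(\sigma_1,p_1)$ of this condition with $p_1>p$.

Let $g(n)$ be the least $t\geq n$ such that $|Z_t|\geq n$ and $k\in K_t$ for every pair $(p,k)$ occurring in $Z_t$ at a position in $[\,|\sigma_1|,n)$. Then $g$ is total and $g\leq_T G$. It suffices to show that every $(\sigma,q)$ extending $(\sigma_1,p_1)$ has an extension which ensures $g(n)\geq m_K(n)$ for some $n>|\sigma|$.

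For each $k$, the condition $(\sigma^\frown(p,k),q)$ extends $(\sigma_0,p)$, whether or not $k\in K$. So using $A$ we can find $\tau_k\supseteq_q\sigma^\frown(p,k)$ and $s_k$ such that $(\tau_k,s_k)$ confirms $\sigma^\frown(p,k)$. Padding with pairs $(q,0)$, we make $n_k=|\tau_k|+1$ greater than $s_k$ and $k$. In the same way, for each $j<n_k$ we find $\tau_{k,j}\supseteq_q\tau_k{}^\frown(p,j)$ and $s_{k,j}$ such that $(\tau_{k,j},s_{k,j})$ confirms $\tau_k{}^\frown(p,j)$. The function $u(k)=\max_{j<n_k}s_{k,j}$ is computable in $A$. Since $K\not\leq_T A$, there is $k\in K-K_{u(k)}$. Let $j$ be a member of $K$ below $n_k$ which is enumerated last. As $k,j\in K$, the condition $(\tau_{k,j},q)$ extends $(\sigma,q)$.

Suppose $\tau_{k,j}\subset Z$, and let $t=g(n_k)$. Since $t>s_k$ we have $Z_t\supseteq\sigma^\frown(p,k)$, so $k\in K_t$. Hence $t>u(k)\geq s_{k,j}$, and $Z_t\supseteq\tau_k{}^\frown(p,j)$. So $j\in K_t$, which means that $t\geq m_K(n_k)$.
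\end{proof}

\section{Large sets and splittings}

It remains to prove part (2) of theorem \ref{secure}. We shall code information along $C$ while avoiding finitely many other reals, as in Kumabe--Slaman forcing \cite{SS}. To obtain minimal degrees we treat the resulting notion of largeness much as bushiness is treated by Kumabe and Lewis \cite{KL} and by Khan and Miller \cite{KM}. This section provides the combinatorics.

\begin{defin}
A \textbf{letter} is either $*$ or a pair $(\rho,b)$ with $\rho\in2^{<\omega}$ and $b<2$. The letter $(\rho,b)$ \textbf{hits} the reals extending $\rho$, and $*$ hits nothing. A \textbf{word} is a finite sequence of letters. For a set of reals $\cY$ we write $\sigma\preceq_{\cY}\tau$ if the word $\tau$ extends $\sigma$ and none of the added letters hits a member of $\cY$. A set of words $F$ is \textbf{$k$-large above} $\sigma$ if for every $\cY$ with $|\cY|\leq k$ there is $\tau\in F$ with $\sigma\preceq_{\cY}\tau$.
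\end{defin}

Letters are coded by numbers, so that words can serve as oracles. The first of the following facts holds by compactness, and the rest are immediate.
\begin{enumerate}
\item[(L1)] A $k$-large set has a finite $k$-large subset. For finite sets, largeness is decidable.
\item[(L2)] If $F_0\cup F_1$ is $2k$-large above $\sigma$, then $F_0$ or $F_1$ is $k$-large above $\sigma$.
\item[(L3)] If $F$ is $k$-large above $\sigma$ and $F_\tau$ is $k$-large above $\tau$ for each $\tau\in F$, then $\bigcup_{\tau\in F}F_\tau$ is $k$-large above $\sigma$.
\item[(L4)] If $F$ is $(k+|\cX|)$-large above $\sigma$, then $\{\tau\in F:\sigma\preceq_{\cX}\tau\}$ is $k$-large above $\sigma$.
\end{enumerate}

There is no bound in terms of $k$ on the size of the finite set in (L1). We therefore need to separate any number of words at a cost in largeness which does not depend on how many there are. The tool is a discrete form of consensus halving (compare \cite{SiSu}), which we prove by a labelling in the style of Matou\v{s}ek \cite{Mat}.

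\begin{lem}\label{tucker}
Let $\mathcal{L}_1,\dots,\mathcal{L}_m$, $m\geq1$, be upward closed families of subsets of a finite set $S$. There are disjoint $U,V\subseteq S$ with $|S-(U\cup V)|\leq m$ such that, for each $i$, $U\in\mathcal{L}_i$ iff $V\in\mathcal{L}_i$.
\end{lem}

\begin{proof}
We may assume that $S=\{1,\dots,n\}$ with $n>m$. Consider the pairs $(U,V)$ of disjoint subsets of $S$, not both empty. Tucker's lemma, in the form used in \cite{Mat}, says the following. If $\chi$ maps these pairs into $\{\pm1,\dots,\pm(n-1)\}$ and $\chi(V,U)=-\chi(U,V)$, then $\chi(U,V)=-\chi(U',V')$ for some pairs with $U\subseteq U'$ and $V\subseteq V'$.

Suppose the lemma fails. If $|U\cup V|<n-m$, put $\chi(U,V)=\pm|U\cup V|$, with positive sign iff $\min(U\cup V)\in U$. Otherwise take the least $i$ such that exactly one of $U,V$ is in $\mathcal{L}_i$, and put $\chi(U,V)=\pm(n-m-1+i)$, with positive sign iff $U\in\mathcal{L}_i$. Two nested pairs cannot have opposite labels of the first kind, since having the same size they would be equal. They cannot have opposite labels of the second kind, since $\mathcal{L}_i$ is upward closed. This contradicts Tucker's lemma.
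\end{proof}

\begin{defin}
A set of words $L$ is \textbf{$k$-rich} for $\Phi$ if, for every $\tau\in L$ and every $\cY$ with $|\cY|\leq k$, there is a $\Phi$-splitting $\tau_0,\tau_1\in L$ with $\tau\preceq_{\cY}\tau_0$ and $\tau\preceq_{\cY}\tau_1$.
\end{defin}

\begin{lem}\label{sep}
Suppose $L$ is $2k$-rich for $\Phi$ and is $k$-large above each of $\eta_1,\dots,\eta_r$. Then there are finite sets $F_i\subseteq L$ of extensions of $\eta_i$, $k$-large above $\eta_i$, such that for $i\neq j$ every member of $F_i$ forms a $\Phi$-splitting with every member of $F_j$.
\end{lem}

\begin{proof}
For $\tau\in L$ and $W\subseteq2^{\ell}$, let $L(\tau,W)$ be the set of $\tau'\supseteq\tau$ in $L$ such that $\Phi(\tau')$ extends a member of $W$. We claim that for any $\tau_1,\dots,\tau_m\in L$ there are $\ell$ and disjoint $U,V\subseteq2^\ell$ such that $L(\tau_i,U)$ and $L(\tau_i,V)$ are both $k$-large above $\tau_i$, for every $i$.

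Given a real $y$, one side of any $\Phi$-splitting has image incompatible with $y$. So by richness and (L3), for any $\tau\in L$ and any finitely many reals, the words in $L$ whose images are incompatible with all of them form a $2k$-large set above $\tau$. Applying this to the reals $\alpha0^\omega$ with $|\alpha|=\ell$, we see that $L(\tau,2^\ell)$ is $2k$-large above $\tau$ for every $\ell$.

For each $i$ and each $m$-tuple of reals, (L1) gives a finite subset of $L$, $2k$-large above $\tau_i$, whose images are incompatible with these reals. The same subset serves for all nearby tuples. By compactness of $(2^\omega)^m$ there is one $\ell$ with the following property: for every $i$ and every $W\subseteq2^\ell$ with $|W|\leq m$, the words in $L$ whose images are incompatible with all members of $W$ form a $2k$-large set above $\tau_i$. By the previous paragraph and (L3), $L(\tau_i,2^\ell-W)$ is then $2k$-large above $\tau_i$.

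Apply lemma \ref{tucker} with $S=2^\ell$, where $\mathcal{L}_i$ consists of those $W$ for which $L(\tau_i,W)$ is $k$-large above $\tau_i$. For the resulting $U$ and $V$, each $L(\tau_i,U\cup V)$ is $2k$-large above $\tau_i$. By (L2) one of $U,V$ is in $\mathcal{L}_i$, and so both are. This proves the claim.

Now start with any finite $k$-large sets $F_i\subseteq L$ of extensions of the $\eta_i$, and treat the pairs $i<j$ in turn. Apply the claim to the members of $F_i\cup F_j$. Replace each $\tau$ in $F_i$ by a finite $k$-large subset of $L(\tau,U)$, and each $\tau$ in $F_j$ by a finite $k$-large subset of $L(\tau,V)$. Largeness is preserved by (L3), and splittings obtained earlier persist.
\end{proof}

\section{The proof of theorem \ref{secure}(2)}

Fix $C\not\leq_T K$ and $Y\not\leq_T C$. The \textbf{message} of a finite or infinite sequence of letters is the sequence of bits $b$ taken from those of its letters $(\rho,b)$ which hit $C$. We shall build a monotone map $U$ from binary strings to words, such that $U(\beta)$ has message $\beta$, each $\bigcup_nU(B\upharpoonright n)$ is computable or of minimal degree, and $Y\not\leq_T C\oplus U$.

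This suffices. If $B\geq_T C\oplus U$ and $B\not\leq_T C$, put $G=\bigcup_nU(B\upharpoonright n)$. Then $G\leq_T B$ and $G$ has message $B$, so $C\oplus G\equiv_T B$. In particular $G$ is incomputable, and so has minimal degree. Thus the degree of $C\oplus U$ secures that of $C$.

We use the cone avoidance theorem of Jockusch and Soare \cite{JSo}: if $X\not\leq_T D$, then every non-empty $\Pi^0_1(D)$ class of reals has a member $R$ with $X\not\leq_T D\oplus R$. Since $C\not\leq_T K$, it gives:

\vspace{4pt}
\noindent$(\ast)$ Every non-empty $\Pi^0_1(K)$ class of $k$-tuples of reals contains a tuple in which $C$ does not occur.

\subsection{The conditions}
Let $\Lambda(\nu,n)$ consist of $*$ and the letters $(\rho,b)$ with $\rho\supseteq\nu$ and $|\rho|\leq n$.

\begin{defin}
Consider a tuple $p=(\sigma,T,\cX,\nu)$ in which $\sigma$ is a word, called the \textbf{stem}; $\nu\subset C$; $\cX$ is a finite set of reals, none extending $\nu$; and $T=(T_n)_{n\in\omega}$ is a uniformly c.e.\ decreasing sequence of sets of words, those in $T_n$ having length at least $n$. A word $\tau$ is \textbf{live} if $\sigma\preceq_{\cX}\tau$, and $L_n$ is the set of live words in $T_n$. We call $p$ a \textbf{condition} if $\sigma\in T_0$ and:

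\vspace{4pt}
\noindent$(\ddagger)$ for all $n,m$, all $\tau\in L_n$ and all $a\in\Lambda(\nu,n)$, $L_m$ is $(n+1)$-large above $\tau a$.

\vspace{4pt}
\noindent We let $[p]$ be the set of infinite sequences of letters with an initial segment in every $L_n$. A condition $(\sigma',T',\cX',\nu')$ \textbf{extends} $p$ if $\sigma'$ is live for $p$, $\cX'\supseteq\cX$ and $T'_n\subseteq T_n$ for all $n$. The extension is \textbf{silent} if $\sigma\preceq_{\{C\}}\sigma'$.
\end{defin}

Taking $a=*$ shows that $L_m$ is $(n+1)$-large above each $\tau\in L_n$. In particular, every $L_m$ contains some $\tau$ with $\sigma\preceq_{\{C\}}\tau$. There is a trivial condition, with $\sigma$, $\nu$ and $\cX$ empty and $T_n$ the set of all words of length at least $n$.

Suppose that $\tau\in L_n$, $|\cY|\leq n$ and $C\notin\cY$. Choose $\nu'$ with $\nu\subseteq\nu'\subset C$ which no member of $\cY$ extends, and put
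\[ p[\tau,n,\cY]=(\tau,(T_{n+m})_{m\in\omega},\cX\cup\cY,\nu'). \]
This is a condition extending $p$. Indeed, no letter in $\Lambda(\nu',m)$ hits a member of $\cX\cup\cY$, so $(\ddagger)$ follows from $(\ddagger)$ for $p$ together with (L4).

We can also add a bit $b$ to the message. Take $\tau\in L_{|\nu|}$ with $\sigma\preceq_{\{C\}}\tau$, and let $a=(\nu,b)$. By $(\ddagger)$ there is $\tau'\in L_1$ with $\tau a\preceq_{\{C\}}\tau'$. We call $p[\tau',1,\emptyset]$ an extension of $p$ \emph{coding} $b$.

\subsection{Forcing minimality}

\begin{lem}\label{min}
For every condition $p$ and functional $\Phi$ there is a silent extension $q$ of $p$ such that, for all $G\in[q]$, $\Phi(G)$ is partial, is computable, or computes $G$.
\end{lem}

\begin{proof}
Call $\tau$ \emph{$k$-quiet} if $\tau\in T_{2k}$ and there is $\cY$, $|\cY|\leq k$, such that the set $\{\tau'\in T_{2k}:\tau\preceq_{\cY}\tau'\}$ contains no $\Phi$-splitting. Such $\cY$, listed as $k$-tuples, form a $\Pi^0_1$ class, uniformly in $\tau$ and $k$. So the set of \emph{quiet} words, those which are $k$-quiet for some $k$, is c.e.\ in $K$. Put $c=|\cX|+1$, and choose $\sigma_1\in L_c$ with $\sigma\preceq_{\{C\}}\sigma_1$.

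\head{Case 1.} Some $k$-quiet $\tau$ has $\sigma_1\preceq_{\cX\cup\{C\}}\tau$. Then $\tau\in L_{2k}$. Let $F_x$ be the c.e.\ set of $\tau'\supseteq\tau$ in $T_{2k}$ with $\Phi(\tau';x)\!\downarrow$. If some $F_x$ is not $2k$-large above $\tau$, then by $(\ast)$ there is a set $\cY$ witnessing this with $C\notin\cY$. For $q=p[\tau,2k,\cY]$ and $G\in[q]$, we have $\Phi(G;x)\!\uparrow$.

Otherwise use $(\ast)$ to choose $\cY$ witnessing that $\tau$ is $k$-quiet, with $C\notin\cY$, and put $q=p[\tau,2k,\cY]$. Suppose that $G\in[q]$ and $\Phi(G)$ is total. Given $x$, search for a finite subset of $F_x$, $k$-large above $\tau$, on which $\Phi(\cdot\,;x)$ has a constant value $v$. One exists by (L1) and (L2). It contains some $\tau'$ with $\tau\preceq_{\cY}\tau'$, and $G$ has arbitrarily long initial segments $\tau''\in T_{2k}$ with $\tau\preceq_{\cY}\tau''$. So $v=\Phi(G;x)$, and $\Phi(G)$ is computable.

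\head{Case 2.} Otherwise the set of quiet words is not $c$-large above $\sigma_1$. By $(\ast)$ there is a set $\cY$ witnessing this with $C\notin\cY$. Let $p'=p[\sigma_1,c,\cY]=(\sigma_1,T',\cX',\nu')$, with live sets $L'_n$. For the rest of the proof `live' refers to $p'$. No live word is quiet, and $|\cX'|\leq2c$.

Put $g(k)=2k+3c$, so that $T'_{g(k)}=T_{2(k+2c)}$. Then $L'_{g(k)}$ is $k$-rich for $\Phi$. To see this, given $\tau\in L'_{g(k)}$ and $\cZ$ with $|\cZ|\leq k$, apply the fact that $\tau$ is not $(k+2c)$-quiet to the set $\cX'\cup\cZ$.

We now enumerate a tree on which splitting is delayed by one level, a device from \cite{KL} and \cite[Section 2]{L07}. As in \cite{KM}, the enumeration may stall above words which we have promised to avoid. Put $w=|\cX'|$, $k_d=d+1+2w$ and $n_d=g(2k_d)$. Note that $n_d\geq k_{d+1}>d$. A \emph{family of depth $d$} is a pair $(\eta,F)$, where $F$ is a finite subset of $T'_{n_d}$ which consists of extensions of $\eta$ and is $k_d$-large above $\eta$.

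Choose $\sigma_2\in L'_{n_0}$ with $\sigma_1\preceq_{\{C\}}\sigma_2$, and begin by enumerating the family $(\sigma_2,\{\sigma_2\})$ of depth $0$. Whenever a family $(\eta,F)$ of depth $d$ has been enumerated, search for:
\begin{itemize}
\item a set $F^*\subseteq F$ which is $(k_d-w)$-large above $\eta$, and
\item for each $\tau\in F^*$ and $a\in\Lambda(\nu',d)$, a family $(\tau a,F_{\tau,a})$ of depth $d+1$, such that any two words taken from sets $F_{\tau,a}$ with different subscripts form a $\Phi$-splitting.
\end{itemize}
This search is effective, by (L1). When it first succeeds, declare the members of $F^*$ to be \emph{nodes of depth $d$} and enumerate the new families as the children of $(\eta,F)$.

The search succeeds if $\eta$ is live. For then the live members of $F$ can serve as $F^*$, by (L4). They belong to $L'_{n_d}$, so by $(\ddagger)$ the set $L'_{n_{d+1}}$ is $k_{d+1}$-large above each $\tau a$. This set is $2k_{d+1}$-rich, and lemma \ref{sep} provides the sets $F_{\tau,a}$.

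Let $S_n$ be the set of nodes of depth at least $n$, and put $q=(\sigma_2,S,\cX',\nu')$. Then $S_n\subseteq T'_n$ and $\sigma_2\in S_0$. To check $(\ddagger)$, let $\tau$ be a live node of depth $d\geq n$, let $a\in\Lambda(\nu',n)$ and let $|\cZ|\leq n+1$. Since $\tau a$ is live, the search for the family $(\tau a,F_{\tau,a})$ succeeds. As $k_{d+1}-w\geq n+1+w$, it yields a node $\tau'$ of depth $d+1$ with $\tau a\preceq_{\cX'\cup\cZ}\tau'$. Repeating this with the letter $*$, we reach such nodes of any greater depth. So $q$ is a condition, and it extends $p$ silently.

Let $G\in[q]$. For each $d$, $G$ extends a node of depth at least $d$, and hence a word from some enumerated family of depth $d$. Words from different families of the same depth form a $\Phi$-splitting, because these families descend from different children of a common ancestor. So with oracle $\Phi(G)$ we may search for an enumerated family $(\eta,F)$ of depth $d$ with $\Phi(\tau)\subseteq\Phi(G)$ for some $\tau\in F$, and conclude that $\eta\subset G$. Since $|\eta|\geq d$, this computes $G$.
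\end{proof}

\subsection{Defining $U$}
At any point of the construction there is a number $l$ such that $U$ has been defined on the strings of length less than $l$. For each $\beta$ of length $l$ we also have a condition $p_\beta=(\sigma_\beta,T^\beta,\cX_\beta,\nu_\beta)$, whose stem has message $\beta$ and extends $U(\gamma)$ for all proper initial segments $\gamma$ of $\beta$. We start with $l=0$ and the trivial condition. To \emph{grow} is to put $U(\beta)=\sigma_\beta$ for each $\beta$ of length $l$, to let $p_{\beta b}$ be an extension of $p_\beta$ coding $b$ for each $b<2$, and to increase $l$ by one.

\head{Stage $2e$.} Replace each $p_\beta$ by the extension given by lemma \ref{min} for $\Phi_e$. Then grow.

\head{Stage $2e+1$.} We ensure that $\Phi_e(C\oplus U)\neq Y$. For each $\beta$ of length $l$ put $c_\beta=|\cX_\beta|$, and choose $\tau_\beta\in T^\beta_{c_\beta}$ with $\sigma_\beta\preceq_{\cX_\beta\cup\{C\}}\tau_\beta$. Consider the sequences $\vec{\cY}=(\cY_\beta)_{|\beta|=l}$ in which $\cY_\beta$ is a $c_\beta$-tuple of reals not extending $\nu_\beta$. The sets $\cX_\beta$ give one such sequence, $\vec{\cX}$.

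A \emph{$\vec{\cY}$-continuation} is a monotone map $v$ from the strings of length $\leq l'$ to words, for some $l'\geq l$, which agrees with $U$ as defined so far and satisfies the following. Whenever $|\beta|=l$ and $\gamma\supseteq\beta$ is in its domain, $v(\gamma)$ has message $\gamma$, $v(\gamma)\in T^\beta_0$ and $\tau_\beta\preceq_{\cY_\beta}v(\gamma)$. The $\vec{\cY}$-continuations are c.e.\ in $C\oplus\vec{\cY}$, uniformly. Hence
\[ \mathcal{P}=\{\vec{\cY}:\mbox{the strings }\Phi_e(C\oplus v),\mbox{ for $\vec{\cY}$-continuations $v$, are pairwise compatible}\} \]
is a $\Pi^0_1(C)$ class.

If $\vec{\cX}\notin\mathcal{P}$, choose an $\vec{\cX}$-continuation $v$ with $\Phi_e(C\oplus v)$ incompatible with $Y$. Let $U$ agree with $v$ on the strings of length less than $l'$. For $\gamma\supseteq\beta$ of length $l'$, take $p_\beta[v(\gamma),0,\emptyset]$ as the condition attached to $\gamma$. Put $l=l'$ and grow. Now $U$ extends $v$, so $\Phi_e(C\oplus U)\neq Y$.

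If $\vec{\cX}\in\mathcal{P}$, use the cone avoidance theorem to choose $\vec{\cY}\in\mathcal{P}$ with $Y\not\leq_T C\oplus\vec{\cY}$. Since $C$ extends $\nu_\beta$, it does not occur in $\cY_\beta$. Replace each $p_\beta$ by $p_\beta[\tau_\beta,c_\beta,\cY_\beta]$, and grow. For every $l'$ which is at least the old value of $l$, the restriction of the final map $U$ to the strings of length $\leq l'$ is then a $\vec{\cY}$-continuation. So if $\Phi_e(C\oplus U)$ is total it is computable in $C\oplus\vec{\cY}$, and it is not $Y$.

\head{The verification.} The odd stages ensure that $Y\not\leq_T C\oplus U$. Let $B$ be any real and let $G=\bigcup_nU(B\upharpoonright n)$. The conditions attached to initial segments of $B$ form a descending sequence, and their stems are initial segments of $G$. Let $p=(\sigma,T,\cX,\nu)$ be one of them. Each coding extension shifts the sequence of sets by one place, so after $n$ further growth steps the stem is a word in $T_n$ which is live for $p$. Hence $G\in[p]$. By the even stages, every total $\Phi_e(G)$ is computable or computes $G$. So $G$ is computable or of minimal degree, as required. \qed

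\begin{thebibliography}{DGLM}

\bibitem[BDL]{BDL} G. Barmpalias, A.R. Day and A.E.M. Lewis-Pye, The typical Turing degree, \emph{Proc. London Math. Soc.} 109 (2014), 1--39; arXiv:1111.1064.

\bibitem[Cai]{Cai} M. Cai, Another note on the join property, \emph{Proc. Amer. Math. Soc.} 143 (2015), 4059--4072.

\bibitem[DGLM]{DGLM} R. Downey, N. Greenberg, A.E.M. Lewis and A. Montalb\'an, Extensions of embeddings below computably enumerable degrees, \emph{Trans. Amer. Math. Soc.} 365 (2013), 2977--3018.

\bibitem[DJS]{DJS} R. Downey, C.G. Jockusch and M. Stob, Array nonrecursive degrees and genericity, in \emph{Computability, Enumerability, Unsolvability}, London Math. Soc. Lecture Note Ser. 224 (1996), 93--104.

\bibitem[EL]{EL} P. Ellison and A.E.M. Lewis, Joining up to the generalized high degrees, \emph{Proc. Amer. Math. Soc.} 138 (2010), 2949--2960.

\bibitem[GMS]{GMS} N. Greenberg, A. Montalb\'an and R.A. Shore, Generalized high degrees have the complementation property, \emph{J. Symbolic Logic} 69 (2004), 1200--1220.

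\bibitem[JSh]{JSh} C.G. Jockusch and R.A. Shore, Pseudo jump operators I: the r.e.\ case, \emph{Trans. Amer. Math. Soc.} 275 (1983), 599--609.

\bibitem[JSo]{JSo} C.G. Jockusch and R.I. Soare, $\Pi^0_1$ classes and degrees of theories, \emph{Trans. Amer. Math. Soc.} 173 (1972), 33--56.

\bibitem[KM]{KM} M. Khan and J.S. Miller, Forcing with bushy trees, \emph{Bull. Symbolic Logic} 23 (2017), 160--180.

\bibitem[KL]{KL} M. Kumabe and A.E.M. Lewis, A fixed-point-free minimal degree, \emph{J. London Math. Soc.} 80 (2009), 785--797.

\bibitem[L05]{L05} A.E.M. Lewis, The minimal complementation property above $0'$, \emph{Math. Logic Quart.} 51 (2005), 470--492.

\bibitem[L07]{L07} A.E.M. Lewis, $\Pi^0_1$ classes, strong minimal covers and hyperimmune-free degrees, \emph{Bull. London Math. Soc.} 39 (2007), 892--910.

\bibitem[L12]{L12} A.E.M. Lewis, A note on the join property, \emph{Proc. Amer. Math. Soc.} 140 (2012), 707--714.

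\bibitem[LP]{LP} A.E.M. Lewis-Pye, The search for natural definability in the Turing degrees, \emph{Computability} 7 (2018), 189--235.

\bibitem[Mar]{Ma} D.A. Martin, Classes of recursively enumerable sets and degrees of unsolvability, \emph{Z. Math. Logik Grundlagen Math.} 12 (1966), 295--310.

\bibitem[Mat]{Mat} J. Matou\v{s}ek, A combinatorial proof of Kneser's conjecture, \emph{Combinatorica} 24 (2004), 163--170.

\bibitem[PR]{PR} D.B. Posner and R.W. Robinson, Degrees joining to $0'$, \emph{J. Symbolic Logic} 46 (1981), 714--722.

\bibitem[Sh]{Sh} R.A. Shore, Direct and local definitions of the Turing jump, \emph{J. Math. Logic} 7 (2007), 229--262.

\bibitem[ShSl]{SS} R.A. Shore and T.A. Slaman, Defining the Turing jump, \emph{Math. Res. Lett.} 6 (1999), 711--722.

\bibitem[SiSu]{SiSu} F.W. Simmons and F.E. Su, Consensus-halving via theorems of Borsuk--Ulam and Tucker, \emph{Math. Social Sci.} 45 (2003), 15--25.

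\bibitem[SlSt]{SlSt} T.A. Slaman and J.R. Steel, Complementation in the Turing degrees, \emph{J. Symbolic Logic} 54 (1989), 160--176.

\end{thebibliography}

\end{document}
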